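\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}

\title{The spin relaxation time of the triangular plaquette model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Glauber dynamics of the \emph{triangular plaquette model} on $\Z^2$, a finite range spin system without kinetic constraints that was predicted by Garrahan and Newman to relax like the East model. We prove that, in infinite volume and at equilibrium, the autocorrelation of a spin drops from $1$ to $0$ at time $\exp\big((2/\ln 3+o(1))\beta^2\big)$ as the inverse temperature $\beta$ diverges. We also find the exponent of its decay before that time. The same holds for every product of spins that is not a product of plaquettes. The best upper bound known for this time was doubly exponential in $\beta$. Our upper bound combines a Poincar\'e inequality for a product measure with East paths along Sierpi\'nski gaskets. For the lower bound we show that neither the surrounding defects nor the entropy of the paths lowers the logarithmic energy barrier to leading order, in contrast with the East model.
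\end{abstract}

\maketitle

\section{Introduction}

In \cite{NM}, Newman and Moore put forward a spin system, which first appeared in \cite{HBH}, as a glass former with neither disorder nor kinetic constraints. It is now called the \emph{triangular plaquette model} (TPM). Every site of $\Z^2$ has a spin in $\{0,1\}$, and $x$ carries a \emph{defect} if the spins at $x$, $x-\mathbf e_1$ and $x-\mathbf e_2$ have an odd sum. A defect costs one unit of energy, and the spins are resampled one at a time at inverse temperature $\beta$. At equilibrium the defects are independent and have density $q\approx e^{-\beta}$.

Flipping one spin toggles three adjacent defects. Flipping a Sierpi\'nski gasket of side $2^k$ toggles only its three corners, and this can be done with about $k$ defects present at any moment \cite{NM}. The East model has the same logarithmic barrier, and Garrahan and Newman \cite{GN} predicted that the TPM also relaxes in a time $e^{\Theta(\beta^2)}$ (see also \cite{JG}). Evaluating the barrier at the typical distance $e^{\beta/2}$ between defects suggests the constant $1/(2\ln2)$ in the exponent. There are two reasons to distrust this computation. The relevant length may be a different one, and the number of paths may compensate for part of the barrier. The second effect does occur in the East model, where it changes the constant \cite{AD,CMRT,CFM}.

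Rigorous work on plaquette models began with the study of their mixing lengths by Chleboun, Faggionato, Martinelli and Toninelli \cite{CFMT}. The dynamics of the square plaquette model was analysed in \cite{CS}. The work closest to ours is that of Bartholdi, Hartarsky and Mitrofanov \cite{BHM}. They prove that the inverse spectral gap of the TPM lies between $e^{\beta^2/C}/C$ and $Ce^{e^{C\beta}}$ in every dimension $d\ge2$. They also find its logarithmic asymptotics on two-dimensional tori of side $2^k$ with $k=o(\beta)$, which typically contain no defect. To our knowledge, the doubly exponential estimate was the only upper bound on the time needed for a spin to decorrelate in infinite volume.

In Theorem~\ref{thm:main} we prove the Garrahan--Newman law for the spin autocorrelation and determine its constant, which is $2/\ln 3$. For the upper bound we combine a variance estimate with the path method, as Couzini\'e \cite{Cou}, building on \cite{MT}, does for the multicolour East model. We select a sparse subset of the lattice that is just large enough to contain the rare help needed to update a site. We apply a Poincar\'e inequality for a product measure on that subset, and then pay for each long range move by an East path. Here the sparse subset is a gasket, and the help comes from the defects lying on it.

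In \cite{Cou} the opposite bound follows by projection onto the East model. No such projection is available for the TPM, and most of this paper is devoted to the lower bound, Theorem~\ref{thm:barrier}. The barrier estimate of \cite{BHM} counts all the defects in a region, so it says nothing about the regions relevant to us, which contain exponentially many. We extend it to this situation with no loss in the leading constant.

\subsection{Construction}
We first fix an algebraic notation for configurations. For $x\in\Z^2$ let $|x|$ be the supremum norm and $B(x,h)$ the set of sites within distance $h$ of $x$.

\begin{definition}[Spins and defects]
We identify $\Omega=\{0,1\}^{\Z^2}$ with the subsets of $\Z^2$ and write $\oplus$ for the symmetric difference. For finite $A$ put $AB=\bigoplus_{x\in A}(x+B)$. Finite sets are then the Laurent polynomials in two variables $X,Y$ over $\F_2$. Let $T=\{0,\mathbf e_1,\mathbf e_2\}=1+X+Y$. The set of \emph{defects} of $\sigma\in\Omega$ is $\eta=\partial\sigma:=T\sigma$.
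\end{definition}

For finite $S$ let $\nabla_Sf(\sigma)=f(\sigma\oplus S)-f(\sigma)$. Let $\nabla_SH(\sigma)$ be the change in the number of defects when $S$ is flipped, so that $|\nabla_SH|\le|\partial S|$. A Gibbs measure is a probability measure $\mu$ on $\Omega$ with
\begin{equation}\label{eq:gibbs}
\mu\big(f(\cdot\oplus S)\big)=\mu\big(f e^{-\beta\nabla_SH}\big)
\end{equation}
for all finite $S$ and bounded $f$. There is exactly one, and under it the defects are independent with density $q=1/(1+e^\beta)$; see \cite{CFMT} and \cite[Theorem 1.1]{BHM}.

\begin{definition}[The TPM process]
The TPM process has generator
\[
\mathcal Lf=\sum_{x\in\Z^2}c_x\nabla_{\{x\}}f,\qquad c_x=\big(1+e^{\beta\nabla_{\{x\}}H}\big)^{-1}.
\]
We always start it from $\mu$, and write $\sigma(t)$ for its state and $\eta(t)=\partial\sigma(t)$.
\end{definition}

The process is reversible, with Dirichlet form $\cD(f)=\frac12\sum_x\mu(c_x(\nabla_{\{x\}}f)^2)$. For finite $A$ let $\varphi_A(\sigma)=(-1)^{|\sigma\cap A|}$. Its \emph{autocorrelation} is
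\[
\cC_A(t)=\mathbb E\big[\varphi_A(\sigma(0))\varphi_A(\sigma(t))\big]=\mu\big(\varphi_A\,e^{t\mathcal L}\varphi_A\big).
\]
By the spectral theorem it is nonnegative and nonincreasing.

\subsubsection{Graphical construction}
The process can be realised with independent rate one Poisson clocks at the sites \cite{Lig}. When the clock at $x$ rings, the spin at $x$ is redrawn from its conditional law under $\mu$. Each such update preserves $\mu$, so the process stays stationary if some of the clocks are switched off. If an event $\mathcal A$ depends only on the defects in a finite set $V$, it can be entered only at a ring of one of at most $3|V|$ clocks. Therefore
\begin{equation}\label{eq:union}
\mathbb P\big(\sigma(t')\in\mathcal A\text{ for some }t'\le t\big)\le(1+3|V|t)\,\mu(\mathcal A).
\end{equation}

\section{Results}
Call a finite set $A$ \emph{nontrivial} if it is not a $\oplus$-sum of plaquettes $x-T$. The empty set counts as such a sum. Our first result identifies the time at which $\varphi_A$ decorrelates.

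\begin{maintheorem}\label{thm:main}
Fix a nontrivial $A$ and $\alpha>0$, and let $t=e^{\alpha\beta^2}$. As $\beta\to\infty$ the following hold.
\begin{itemize}
\item[(A)] If $\alpha>2/\ln3$, then $\cC_A(t)\to0$.
\item[(B)] If $\alpha<2/\ln3$, then $1-\cC_A(t)=\exp\big(-(2-\alpha\ln3)\beta+o(\beta)\big)$.
\end{itemize}
In particular, for every $\varepsilon\in(0,1)$,
\[
\lim_{\beta\to\infty}\frac1{\beta^2}\ln\inf\{t:\cC_A(t)\le\varepsilon\}=\frac2{\ln3}.
\]
\end{maintheorem}

\begin{example}
Every set of one or two sites is nontrivial, by Lemma~\ref{lem:neutral}(i). For $A=\{0\}$ we obtain the usual spin autocorrelation.
\end{example}

The second result describes how a spin can change before this time.

\begin{maintheorem}\label{thm:barrier}
Fix $0<\alpha<\alpha'<2/\ln3$ and let $t=e^{\alpha\beta^2}$. There is a constant $m$ such that, for $\beta$ large, the following holds with probability at least $1-e^{-3\beta}$. If $\sigma_0(t)\ne\sigma_0(0)$, then there is a finite set $S\ni0$ with
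\[
\partial S\subset\eta(0)\oplus\eta(t),\qquad|\partial S|\le m,\qquad\diam\partial S\le2^{\alpha'\beta}.
\]
\end{maintheorem}

\begin{remark}
The constant has a simple explanation. By time $e^{\beta k}$ the gaskets of side $2^k$ have equilibrated, and $3^k$ of them contain the origin. A gasket has a defect at one of its corners with probability of order $q$, and in that case it is found flipped with probability of order $q$. The spin is lost when $3^kq^2\approx1$. Part (B) can be read as $1-\cC_A(t)\approx q^2t^{(\ln3)/\beta}$.
\end{remark}

\begin{remark}
In \cite{BHM} a defect costs two units of energy, and in that normalisation our constant is $8/\ln3$. The proofs apply equally to Metropolis rates. They are specific to two dimensions, and they give no upper bound on the inverse spectral gap.
\end{remark}

\section{Key tools}
The \emph{gasket} of order $i$ is
\[
G_i=T^{2^i-1}=\Big\{\sum_{l<i}2^l\tau_l:\tau_l\in T\Big\}.
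\]
It has $3^i$ sites, which are distinct modulo $2^i$. Its defects are its three \emph{corners}, $\partial G_i=T^{2^i}=\{0,2^i\mathbf e_1,2^i\mathbf e_2\}$.

\subsection{A Poincar\'e inequality and the path method}

\begin{lemma}\label{lem:poincare}
Let $S_1,\dots,S_N$ be finite sets such that the $\partial S_j$ are pairwise disjoint triples and every $|A\cap S_j|$ is odd. For all $f\in L^2(\mu)$,
\[
\mu(\varphi_Af)\le e^{-Nq^2/2}\|f\|_2+\Big(\frac14\sum_j\mu\big((\nabla_{S_j}f)^2\big)\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the $\sigma$-algebra of events invariant under flipping each $S_j$. Given $\mathcal F$, the configuration ranges over an orbit isomorphic to $\{0,1\}^N$. By \eqref{eq:gibbs} and the disjointness of the triples, its law is a product measure. The Poincar\'e inequality for product measures gives
\[
\mu(\var(f\mid\mathcal F))\le\frac14\sum_j\mu((\nabla_{S_j}f)^2).
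\]

Let $\pi_j$ be the smaller weight in the $j$-th factor. It depends only on the defects in $\partial S_j$, and equals $q$ if there is exactly one. Each flip changes the sign of $\varphi_A$, so
\[
\|\mu(\varphi_A\mid\mathcal F)\|_2^2=\prod_j\mu\big(1-4\pi_j(1-\pi_j)\big)\le\big(1-12q^2(1-q)^3\big)^N\le e^{-Nq^2}.
\]
Now write $\mu(\varphi_Af)=\mu(\mu(\varphi_A\mid\mathcal F)f)+\mu(\operatorname{Cov}(\varphi_A,f\mid\mathcal F))$ and apply Cauchy--Schwarz to both terms.
\end{proof}

The next lemma uses the East-like path of Newman and Moore \cite{NM}.

\begin{lemma}[The path method]\label{lem:path}
If $S$ is a translate of $G_k$, then
\[
\mu\big((\nabla_Sf)^2\big)\le4\cdot3^ke^{\beta(k+6)}\cD(f).
\]
\end{lemma}
\begin{proof}
We claim that for every naming $(u,v,w)$ of the corners, $S$ can be enumerated so that each nonempty initial segment has a defect at $u$ and at most $k+1$ defects outside $\{u,v\}$. This is clear for $k=0$. For $k\ge1$, the set $S$ consists of three translates of $G_{k-1}$ with corners
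\[
(u,m_{uw},m_{uv}),\qquad(m_{uv},v,m_{vw}),\qquad(m_{vw},m_{uw},w),
\]
where $m_{uv}$ is the midpoint of $u$ and $v$, and so on. Enumerate them in this order and with these namings. The last two do not touch $u$. While the second is in progress the defect at $m_{uv}$ is cancelled, and while the third is in progress so is the one at $m_{vw}$. Hence every defect outside $\{u,v\}$ is either $m_{uw}$ or one of the $k$ allowed by induction in the current translate. This proves the claim.

Write $\nabla_Sf$ as a telescopic sum along this enumeration and use Cauchy--Schwarz. All initial segments have at most $k+3$ defects, so \eqref{eq:gibbs} gives
\[
\mu((\nabla_Sf)^2)\le3^ke^{\beta(k+3)}\sum_{x\in S}\mu((\nabla_{\{x\}}f)^2).
\]
It remains to use $c_x\ge e^{-3\beta}/2$.
\end{proof}

\subsection{Neutral sets and decimation}
A finite set $Z$ is \emph{neutral} if $Z=\partial S$ for a finite $S$. This $S$ is unique and depends additively on $Z$. We call it the \emph{filling} $\Fill(Z)$. Let $\chi(Z)\in\F_2(X)$ be obtained by substituting $Y=1+X$. Then $Z$ is neutral if and only if $\chi(Z)=0$. Note that $A$ is nontrivial exactly when $-A$ is not neutral.

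\begin{lemma}\label{lem:neutral}
\begin{enumerate}[(i)]
\item A nonempty neutral set has at least three sites.
\item The filling of a neutral set $Z$ lies in the smallest rectangle containing $Z$. If $\diam Z<2^j$, then $|\Fill(Z)|\le3^j|Z|$.
\item There is a constant $\gamma_0\in\mathbb N$ with the following property. If two sets of diameter at most $6$ are at distance at least $\gamma_0$ and have a neutral union, then both are neutral.
\end{enumerate}
\end{lemma}
\begin{proof}
The images $X^a(1+X)^b$ of the monomials are nonzero and distinct, which gives (i). The first part of (ii) follows by comparing extreme degrees in $X$ and in $Y$. For the second part, $G_jZ=T^{2^j}\Fill(Z)$ consists of three disjoint copies of $\Fill(Z)$. In (iii), write the sets as $x+Z$ and $x'+Z'$ with $0\in Z\cap Z'$. There are finitely many pairs $(Z,Z')$, and for each of them the equation $\chi(x+Z)=\chi(x'+Z')\ne0$ determines $x-x'$.
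\end{proof}

\begin{definition}[Decimation]
Fix $i\ge0$ and $y\in\Z^2$. For a set of spins $S$ and a set of defects $Z$ let
\[
S^y=\{x:y+2^ix\in S\},\qquad\cR_yZ=(G_iZ)^y.
\]
We say that $y$ \emph{sees} $p$ if $\cR_y\{p\}\ne\emptyset$.
\end{definition}

The order $i$ will be clear from the context. The map $\cR_y$ is additive, and changing $y$ by a multiple of $2^i$ only translates its image. If $y$ sees $p$, then $\cR_y\{p\}$ is a single site $x$, and $|y+2^ix-p|<2^i$. Since $G_iT=T^{2^i}$, we have
\begin{equation}\label{eq:commute}
\cR_y(\partial S)=\partial(S^y).
\end{equation}
For $i=1$ this is the renormalisation map of \cite{ABB,BHM}.

\begin{lemma}\label{lem:charge}
If a finite set $Z$ is not neutral, then $\cR_yZ$ is not neutral for at least $3^i$ classes of $y$ modulo $2^i$.
\end{lemma}
\begin{proof}
Decimations of order $i$ are compositions of $i$ decimations of order one, so it suffices to take $i=1$. Write $TZ=Z_{00}^2+XZ_{10}^2+YZ_{01}^2+XYZ_{11}^2$, where $Z_e=\cR_eZ$. Applying $\chi$ gives a linear relation over $\F_2(X^2)$ between $1$, $X$, $1+X$ and $X+X^2$, with coefficients $\chi(Z_e)^2$. Any two of these four elements are independent. So either at least three coefficients are nonzero, or all vanish. In the latter case $T^2$ divides $TZ$, and $Z$ is neutral.
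\end{proof}

\subsection{The barrier with few defects}
The following is a version for spins of \cite[Theorem 2.2]{BHM}. Its proof uses their renormalisation map and their observations on how plaquettes meet each other and meet triangles.

\begin{lemma}\label{lem:barrier}
Let $W_0,\dots,W_N\subset\Z^2$ satisfy $W_\nu=W_{\nu-1}\oplus(x_\nu+T)$. Suppose that each $W_\nu$ has at most $b$ sites in $B(x,2^{b+2})$, and that $W_0$ and $W_N$ have none there. Then $x_\nu=x$ for an even number of $\nu$.
\end{lemma}
\begin{proof}
Take $x=0$. Let $n_b=2^{b+1}-2$ and
\[
\Delta_b=\{(v,w)\in\Z^2:v,w\ge-n_b,\ v+w\le n_b\}\subset B(0,2^{b+2}).
\]
We prove the statement with $\Delta_b$ in place of the ball, by induction on $b$. For $b=0$ no $W_\nu$ contains the origin, so $x_\nu$ is never $0$.

Let $b\ge1$ and let $\cR=\cR_0$ be of order one. Thus $x\in\cR W$ if and only if $W$ has an odd number of sites in $2x-T$. These triples are disjoint, and they lie in $\Delta_b$ for $x\in\Delta_{b-1}$. By \eqref{eq:commute}, a step at $2x$ becomes a step at $x$ in the sequence $(\cR W_\nu)$, and all other steps disappear. This sequence has at most $b$ sites in $\Delta_{b-1}$, and none at its two ends. We modify it so that it has at most $b-1$.

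Consider a maximal run of indices with $|\cR W_\nu\cap\Delta_{b-1}|=b$. In this run, $W_\nu\cap\Delta_b$ consists of exactly one site in each triple $2x-T$ with $x\in\cR W_\nu\cap\Delta_{b-1}$. A translate of $T$ meets $\Delta_b$ in $0$, $1$ or $3$ sites. Hence the steps inside the run do not touch $\Delta_b$, and the sets $W=W_\nu\cap\Delta_b$ and $\widehat W=\cR W_\nu\cap\Delta_{b-1}$ are constant.

The steps entering and leaving the run are at sites $2x$ and $2x'$ such that $x+T$ and $x'+T$ meet $\Delta_{b-1}$. Then $2x+T$ and $2x'+T$ lie in $\Delta_b$. Each contains at least two sites of $W$, as otherwise the bound $b$ would be exceeded. If $x=x'$, delete both steps.

If $x\ne x'$, then $2x+T$ and $2x'+T$ are disjoint. For $\tau\in T$ the site $2x+\tau$ lies in the triple $2(x+\tau)-T$, so $(x+T)\cup(x'+T)$ contains at least four sites of $\widehat W$. Two translates of $T$ share at most one site. Therefore $(x+T)\oplus(x'+T)$ has either six sites with at least four in $\widehat W$, or four sites with at least three in $\widehat W$. Exchanging the two steps thus lowers the count in the run to at most $b-2$.

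Neither change affects the parity of the number of steps at $0$, and the induction hypothesis applies.
\end{proof}

\subsection{Overlaps of gaskets}
The \emph{digit distance} $d(p,p')$ is the least number of vectors $\pm2^l\mathbf e_1$, $\pm2^l\mathbf e_2$, $l\ge0$, with sum $p-p'$. A set is \emph{$h$-connected} if it is connected for the relation $d\le h$. A vector of norm at most $2^K$ is determined by its residue modulo $2^{K+2}$, so
\begin{equation}\label{eq:ball}
\#\{v:|v|\le2^K,\ d(0,v)\le h\}\le(4K+9)^h.
\end{equation}

\begin{lemma}\label{lem:overlap}
For all $i,u,p$ we have $|(u+G_i)\cap(p+G_i)|\le2e^{-d(u,p)/20}3^i$. If $|p-u|\le M2^i$, then the fraction of $y\in u+G_i$ that see $p$ is at most $C(M)e^{-d(u,p)/20}$.
\end{lemma}
\begin{proof}
We may assume that $|u-p|<2^i$. Write $u-p=v-2^ie$ with $v\in[0,2^i)^2$ and $e\in\{0,1\}^2$. Let $v_0,\dots,v_{i-1}\in\{0,1\}^2$ be the binary digits of $v$, and let $h$ be the number of $l$ with $v_l\ne v_{l+1}$. Then $d(u,p)\le4h+6$.

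Let $g$ be uniform in $G_i$, so that its digits are independent and uniform in $T$. Add $g$ to $v$, and let $k_l\in\{0,1\}^2$ be the carry into position $l$. Then $u+g\in p+G_i$ if and only if none of the first $i$ digits of the sum is $(1,1)$ and $k_i=e$. If $k_l\ne v_l$, the $l$-th digit is $(1,1)$ with conditional probability $1/3$. If $k_l=v_l$, then $k_{l+1}=v_l$. So $k_l\ne v_l$ at no fewer than $h/2$ positions, and
\begin{equation}\label{eq:changes}
3^{-i}|(u+G_i)\cap(p+G_i)|\le(2/3)^{h/2}.
\end{equation}
This gives the first claim. For the second, $y\in u+G_i$ sees $p$ only if $y\in p-2^ix+G_i$ for one of at most four vectors $x$, all of norm at most $M+1$.
\end{proof}

\begin{corollary}\label{cor:split}
If $Z$ is neutral and $h\ge20\ln(2|Z|^2)$, then the $h$-connected components of $Z$ are neutral.
\end{corollary}
\begin{proof}
Suppose that a component $Z'$ is not neutral, and let $Z''=Z\setminus Z'$. Lemma~\ref{lem:charge} gives $|G_iZ'|\ge3^i$. On the other hand $G_iZ'\oplus G_iZ''=T^{2^i}\Fill(Z)$ has bounded size. So $|G_iZ'\cap G_iZ''|\ge(1-o(1))3^i$ as $i\to\infty$. But Lemma~\ref{lem:overlap} bounds this intersection by $2|Z'||Z''|e^{-h/20}3^i\le3^i/4$.
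\end{proof}

Our last tool will stop small errors from adding up. Let $\mathcal V_m$ be the set of all numbers $3^{-i}|B|$, where $i\ge0$ and $B$ is a subset of a translate of $G_i$ obtained by Boolean operations from it and $m$ other translates of $G_i$.

\begin{lemma}[Gap lemma]\label{lem:gap}
For every $m$ there is a constant $C$ such that, for $\varepsilon$ small, some interval of length $\exp(-(\ln\frac1\varepsilon)^C)$ in $(0,\varepsilon)$ is disjoint from $\mathcal V_m$.
\end{lemma}
\begin{proof}
All constants depend only on $m$. Let $\mathcal W$ be the set of numbers $3^{-i}|\bigcap_{j=0}^m(p_j+G_i)|$, with repetitions among the $p_j$ allowed. We claim that, for $h\ge2$, the set $\mathcal W\cap[e^{-h},1]$ is covered by $h^{Ch}$ intervals of length $e^{-h^2}$.

Perform the addition from the proof of Lemma~\ref{lem:overlap} for all the differences $p_0-p_j$ at once. The tuple of carries is a Markov chain, which we kill when a digit $(1,1)$ appears. Hence a nonzero element of $\mathcal W$ is an entry of a product $M_{w_0}\cdots M_{w_{i-1}}$. Here $w_l$ is the tuple of $l$-th digits, and the $M_w$ form a finite family of substochastic matrices. If the entry is at least $e^{-h}$, then by \eqref{eq:changes} the word $w_0\dots w_{i-1}$ has at most $Ch$ constant runs. By Perron--Frobenius theory, the powers of each $M_w$ approach a periodic sequence exponentially fast. We can therefore shorten every run to length at most $Ch^2$ while changing the entry by at most $e^{-h^2}/2$. There are at most $h^{Ch}$ words of this kind, which proves the claim.

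By inclusion--exclusion, an element of $\mathcal V_m$ is a combination of $2^m$ elements of $\mathcal W$ with integer coefficients bounded by $2^m$. Put $h_0=\ln(1/\varepsilon)$ and $h_{\nu+1}=h_\nu^2$. For some $\nu\le2^m$, none of these $2^m$ elements lies in $[e^{-h_{\nu+1}},e^{-h_\nu})$. By the claim, the combination then lies in one of $h_\nu^{Ch_\nu}$ fixed intervals of length $4^me^{-h_\nu^2}$. For small $\varepsilon$, the intervals for all $\nu\le2^m$ have total length at most $\varepsilon/2$, and there are at most $\exp(h_{2^m}^2)$ of them. One of the gaps they leave in $(0,\varepsilon)$ has the required length.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Part (A) and the lower bound in part (B) follow from the tools above. The upper bound in part (B) uses Theorem~\ref{thm:barrier}, which is proved in Section~\ref{sec:barrier}.

\subsection{Relaxation along gaskets: Proof of Theorem \ref{thm:main}(A)}
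The number $|A\cap(x+G_k)|$ is odd exactly when $-x\in G_k(-A)$. By Lemma~\ref{lem:charge} there are $3^k$ such $x$ that are distinct modulo $2^k$. The corresponding gaskets $x+G_k$ have pairwise disjoint sets of corners. Apply Lemmas~\ref{lem:poincare} and~\ref{lem:path} to them, with $f=e^{t\mathcal L}\varphi_A$. Since $\|f\|_2\le1$ and $\cD(f)\le1/t$, we get
\begin{equation}\label{eq:upper}
\cC_A(t)\le e^{-3^kq^2/2}+\big(9^ke^{\beta(k+6)}/t\big)^{1/2}.
\end{equation}
Take $k=\lfloor\alpha''\beta\rfloor$ with $0<\alpha''<\alpha$. The second term is then at most $e^{-c\beta^2}$ for some $c>0$. If $\alpha>2/\ln3$ we can choose $\alpha''>2/\ln3$, and the first term tends to zero as well.\qed

\subsection{The early decay: Proof of Theorem \ref{thm:main}(B)}
Let $\alpha<2/\ln3$. With the same $k$, \eqref{eq:upper} gives $1-\cC_A(t)\ge3^kq^2/4$ for large $\beta$. Letting $\alpha''\uparrow\alpha$ proves the lower bound.

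For the upper bound, translation invariance gives
\[
1-\cC_A(t)\le2|A|\,\mathbb P(\sigma_0(t)\ne\sigma_0(0)).
\]
Let $\alpha'\in(\alpha,2/\ln3)$ and let $S$ be as in Theorem~\ref{thm:barrier}. For $h=20\ln(2m^2)$, the $h$-connected components of $\partial S$ are neutral by Corollary~\ref{cor:split}. Their fillings add up to $S$, so one of them, say $Z$, has $0\in\Fill(Z)$.

By \eqref{eq:ball} there are $\beta^{O(1)}$ possibilities for $Z$ up to translation. By Lemma~\ref{lem:neutral}(ii), each has $O(3^{\alpha'\beta})$ translates whose filling contains the origin. Since $|Z|\ge3$, two sites of $Z$ lie in $\eta(0)$ or two lie in $\eta(t)$. For a given $Z$ this has probability at most $m^2q^2$. Thus
\[
\mathbb P(\sigma_0(t)\ne\sigma_0(0))\le e^{-3\beta}+\beta^{O(1)}3^{\alpha'\beta}q^2,
\]
and we let $\alpha'\downarrow\alpha$.\qed

\section{The barrier at positive density: Proof of Theorem \ref{thm:barrier}}\label{sec:barrier}
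We divide the scales up to $2^{\alpha'\beta}$ into windows of about $b$ dyadic scales each, where $b$ is a large constant. We show that a rearrangement at the top of a window contains one at the bottom of the window, during which more than $b$ defects at small digit distance are present elsewhere. Iterating, we find one moment at which such a group exists for every window. The groups have little entropy, so this moment is as unlikely as the full barrier predicts. Nested time intervals were used in a similar way by Bravyi and Haah \cite{BH}, to obtain logarithmic barriers up to a constant factor in the absence of other defects.

\subsection{Preliminary constructions}
\subsubsection{Scales}
Let $\gamma=\gamma_0+6$ and $c_0=2(2\gamma+9)^2$. For an integer $b\ge c_0$, let $\lambda$ be the least power of two with $\lambda\ge128b$, and put
\[
b'=b+c_0,\qquad2^\kappa=\lambda^22^{b'},\qquad\ell_j=2^{\kappa j}.
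\]
Since $\kappa=b+O(\ln b)$, we can fix $b$ so that
\begin{equation}\label{eq:b}
(b-2)\alpha'/\kappa>\alpha.
\end{equation}
Let $J$ be the largest integer with $\lambda\ell_J\le2^{\alpha'\beta}$, and put
\[
r=\lceil\beta^{1/5}\rceil,\qquad R=\lceil\beta^{1/2}\rceil,\qquad n=\lceil\beta^3\rceil,\qquad\delta=e^{-r/50}.
\]
From now on, constants may depend on $\alpha$, $\alpha'$ and $b$, and $\beta$ is large.

Let $\Lambda=B(0,t^2)$, and switch off the clocks at all $x$ with $x+T\not\subset\Lambda$. This changes the process in $B(0,t)$ before time $t$ only if there is a chain of $N=\lfloor t^2/2\rfloor$ successive rings that ends in $B(0,t)$ and has steps in $T-T$. The probability of this is at most $|B(0,t)|(7t)^N/N!\le e^{-t}$. We may therefore work with the restricted process.

Let $\sigma^0,\sigma^1,\dots$ be its successive configurations up to time $t$. Consecutive ones differ in one spin. Write
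\[
\eta^s=\partial\sigma^s,\qquad D(s,s')=\eta^s\oplus\eta^{s'}\subset\Lambda.
\]
By \eqref{eq:ball}, at most $\beta^{3h}$ sites of $\Lambda$ are within digit distance $h$ of a given one.

\subsubsection{Good configurations}
A \emph{crowd} is a set of $b+1$ sites at pairwise digit distances at most $R$. A set is \emph{thin} if it contains no crowd. We will often use that, for $k\le3$,
\begin{equation}\label{eq:thin}
\text{an $r$-connected subset of a union of $k$ thin sets has at most $kb$ sites.}
\end{equation}
Indeed, a larger one has a connected subset of $kb+1$ sites, whose digit diameter is at most $kbr\le R$.

Let $\mathcal N(\eta)$ be the set of $p\in\Lambda$ that are within digit distance $2r$ of at least two sites of $\eta\cap\Lambda$. Let $w_i(u,p)$ be the fraction of $y\in u+G_i$ that see $p$.

\begin{definition}[Good configuration]
A set of defects $\eta$ is \emph{good} if the following hold.
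\begin{enumerate}[(G1)]
\item No $R$-connected set of $n$ sites of $\Lambda$ contains $n/3$ or more defects.
\item For all $i\le\alpha'\beta$ and $u\in\Lambda$, the sum of $w_i(u,p)$ over the $p\in\mathcal N(\eta)$ with $|p-u|\le2^{\kappa+1+i}$ and $d(p,u)>R/2$ is at most $e^{-r}$.
\item The set $\eta\cap B(0,\lambda\ell_J)$ does not contain $J$ disjoint crowds.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
With probability at least $1-e^{-c\beta^2}$, for some $c>0$, all the $\eta^s$ are good. Moreover, $\eta\cap B(0,\lambda\ell_J)$ is thin with $\mu$-probability at least $1-e^{-(b-2)\beta}$.
\end{lemma}
\begin{proof}
Condition (G1) fails with $\mu$-probability at most $|\Lambda|(e\beta^{3R})^n2^nq^{n/3}\le e^{-\beta^3}$.

For (G2), fix $i$ and $u$. Each $y$ sees $O(3^i)$ of the sites in question, and $\mu(p\in\mathcal N(\eta))\le\beta^{12r}q^2$. Since $\alpha'\ln3<2$, the sum has mean at most $e^{-c\beta}$. By Lemma~\ref{lem:overlap} each term is at most $w=Ce^{-R/40}$. Colour $\Lambda$ with $\beta^{12r}$ colours so that sites of equal colour are at digit distance more than $4r$. The terms of one colour are independent, so their sum $\Sigma$ satisfies $\mu(e^{\Sigma/w})\le e^{2\mu(\Sigma)/w}$. As $r\ln\beta=o(R)$, this gives
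\[
\mu\big(\Sigma\ge e^{-r}\beta^{-12r}\big)\le\exp(-e^{R/50}).
\]
Summing over colours, $i$ and $u$, we see that (G2) fails with probability at most $e^{-\beta^3}$.

The number of crowds in $B(0,\lambda\ell_J)$ is at most $C4^{\alpha'\beta}\beta^{3Rb}\le e^{3\beta}$. Hence $\eta$ contains $k$ disjoint ones with probability at most $e^{-(b-2)\beta k}$. The case $k=1$ is the second claim.

The first claim follows from \eqref{eq:union}. For (G1) and (G2) we take $V=\Lambda$. For (G3) we take $V=B(0,\lambda\ell_J)$, which has $e^{O(\beta)}$ sites, and use $k=J$ and \eqref{eq:b}.
\end{proof}

For the rest of this subsection and in the next one, we assume that all the $\eta^s$ are good. The arguments there are deterministic. The first shows that a typical decimation ignores almost all changes.

\begin{lemma}\label{lem:typical}
For all $s\le s'$, the $r$-connected components of $D(s,s')$ are neutral and have fewer than $n$ sites. Moreover, let $i\le\alpha'\beta$ and $u\in\Lambda$. Then at most a fraction $\delta$ of the $y\in u+G_i$ see some $p\in D(s,s')$ with $|p-u|\le2^{\kappa+1+i}$ and $d(p,u)>r/2$.
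\end{lemma}
\begin{proof}
We prove the first claim by induction on $s'$. Let $D=D(s,s')$ and $D'=D(s,s'+1)=D\oplus(x+T)$. Let $V$ be the $r$-connected component of $D\cup(x+T)$ that contains $x+T$. All but three of its sites lie in $\eta^s\cup\eta^{s'}$, so $|V|<n$ by (G1). The set $V\cap D$ is neutral by induction, and hence so is $V\cap D'$. By Corollary~\ref{cor:split} the components of $V\cap D'$ are neutral. The other components are unchanged.

By Lemma~\ref{lem:neutral}(i), each $p\in D(s,s')$ therefore lies in an $r$-connected triple of $D(s,s')$. Two sites of this triple belong to the same one of $\eta^s$ and $\eta^{s'}$. So $D(s,s')\subset\mathcal N(\eta^s)\cup\mathcal N(\eta^{s'})$. By (G2), the sites with $d(p,u)>R/2$ account for a fraction at most $2e^{-r}$. By (G1) there are fewer than $2n$ sites with $d(p,u)\le R/2$. By Lemma~\ref{lem:overlap}, each of those with $d(p,u)>r/2$ accounts for at most $Ce^{-r/40}$.
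\end{proof}

\subsubsection{Crossings}
Two sites are \emph{$\ell$-adjacent} if $|p-p'|\le\ell$ and $d(p,p')\le r$. The components of a set for this relation are its \emph{$\ell$-clusters}.

\begin{definition}[Regular pairs and crossings]
A pair $s<s'$ is \emph{$\ell$-regular at $x$} if both of the following hold.
\begin{itemize}
\item Every $\ell$-cluster of $D(s,s')$ that meets $B(x,2b\ell)$ is neutral and has at most $2b$ sites.
\item The sum of the fillings of these clusters agrees with $\sigma^s\oplus\sigma^{s'}$ at $x$.
\end{itemize}
The triple $(x,s,s')$ is an \emph{$\ell$-crossing} if the pair is not $\ell$-regular at $x$, and both $\eta^s\cap B(x,\lambda\ell)$ and $\eta^{s'}\cap B(x,\lambda\ell)$ are thin.
\end{definition}

By Lemma~\ref{lem:neutral}(ii), a neutral $\ell$-cluster of at most $2b$ sites that misses $B(x,2b\ell)$ does not have $x$ in its filling.

\subsection{Descending through one window}

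\begin{proposition}\label{prop:descent}
Let $0\le j<J$, $\ell=\ell_j$ and $L=\ell_{j+1}$. Let $(z,s,s')$ be an $L$-crossing with $Q:=B(z,\lambda L)\subset\Lambda$. Then there is an $\ell$-crossing $(x,\tilde s,\tilde s')$ with $s\le\tilde s<\tilde s'\le s'$ and $B(x,\lambda\ell)\subset Q$, such that $\eta^\tau$ contains a crowd in $Q\setminus B(x,\lambda\ell)$ whenever $\tilde s<\tau<\tilde s'$.
\end{proposition}

\begin{proof}
We assume that there is no such $\ell$-crossing and show that $(s,s')$ is $L$-regular at $z$, a contradiction. Put $\rho=\lambda\ell=2^i$, so that $L=\lambda2^{b'}\rho$. All decimations have order $i$. Let $Q_1=B(z,\lambda L/3)$.

\medskip
\textbf{Step 1: Cutting the trajectory into local moves.}
Say that a site $x$ \emph{covers} the time $\tau$ if $(\eta^\tau\cap Q)\setminus B(x,\rho)$ is thin. Every site covers $s$ and $s'$. Put $s_0=s$ and $x_0=z$. If $s_a<s'$, let $s_{a+1}$ be the first later time that is covered by a site at distance more than $\gamma\rho$ from $x_a$, and let $x_{a+1}$ be such a site. This sequence of times ends at $s'$.

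Fix a step $a$. Call $x$ \emph{free} if $B(x,\rho)\subset Q$ and $x$ is at distance more than $\gamma\rho$ from both $x_a$ and $x_{a+1}$. For a free $x$, both $\eta^{s_a}$ and $\eta^{s_{a+1}}$ are thin in $B(x,\rho)$, and $x$ covers no time strictly between $s_a$ and $s_{a+1}$. By our assumption, $(s_a,s_{a+1})$ is $\ell$-regular at every free site.

Let $\cZ$ be the family of $\ell$-clusters of $D(s_a,s_{a+1})$ that meet $B(x,2b\ell)$ for some free $x$. They are disjoint, neutral and of diameter less than $2b\ell<\rho$. They lie in $Q$ and avoid $B(x_a,\rho)\cup B(x_{a+1},\rho)$. By regularity, the set
\begin{equation}\label{eq:E}
E=\sigma^{s_a}\oplus\sigma^{s_{a+1}}\oplus\bigoplus_{Z\in\cZ}\Fill(Z)
\end{equation}
contains no free site. Its defects are $\partial E=D(s_a,s_{a+1})\setminus\bigcup\cZ$.

Let $\Xi=B(x_a,\gamma\rho+1)\cup B(x_{a+1},\gamma\rho+1)$. We regard $\Xi$ as one piece if the two balls intersect, and as two pieces otherwise. Each piece has diameter at most $L$. Let $\Xi_0$ be the union of the pieces that meet $Q_1$, and let $E_0=E\cap\Xi_0$. Since $E$ contains no free site,
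\begin{equation}\label{eq:E0}
E\cap Q_1\subset E_0,\qquad\partial E\cap Q_1\subset\partial E_0=\partial E\cap\Xi_0.
\end{equation}

We also need a graph $\mathcal G_a$. Its vertex set is $\Xi\cup D(s,s_a)\cup D(s,s_{a+1})$. Two vertices are joined if they are $L$-adjacent or lie in the same ball of $\Xi$. Consider a shortest path in the subgraph induced on $Q$. It has at most two vertices in each ball, and these are consecutive. Its other vertices form at most three $r$-connected stretches in a union of three thin sets. By \eqref{eq:thin} it has at most $9b+4$ vertices. Every edge has length at most $L$, so
\begin{equation}\label{eq:diam}
\text{components of $\mathcal G_a$ that meet $B(z,20bL)$ have diameter at most $10bL$.}
\end{equation}
Here we used that such a component is too short to leave $Q$.

\medskip
\textbf{Step 2: Most decimations stay below the barrier in one step.}
Fix $u\in B(z,30bL)$ and let $U=\{p:d(p,u)\le R/2\}$. For $y\in u+G_i$ put
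\[
W_a(y)=\cR_y(\eta^{s_a}\cap Q\cap U).
\]
Split $\eta^{s_a}\cap Q\cap U$ into its part $I_a$ inside $B(x_a,\rho)$ and its part $O_a$ outside. Since $x_a$ covers $s_a$, we have $|O_a|\le b$.

Write $\hat p=(p-u)/\rho$. If $y$ sees $p$, then $\cR_y\{p\}$ is at distance less than $2$ from $\hat p$. Let $\widehat Q$ be the set of integer points within distance $\lambda L/(4\rho)$ of $\hat z$. Only sites of $Q_1$ can be mapped into $\widehat Q$. Call an integer point \emph{exceptional} if it is within distance $3$ of $\hat p$ for some $p\in\Xi$. There are at most $c_0$ exceptional points.

Write $W\sim W'$ if one can go from $W$ to a set that agrees with $W'$ on $\widehat Q$ by adding translates of $T$ one at a time, with at most $b'$ sites in $\widehat Q$ throughout. This is an equivalence relation on the sets with at most $b'$ sites in $\widehat Q$, which include all the $W_a(y)$.

Call $y$ \emph{typical} for a pair of times $(\tau,\tau')$ if every site of $D(\tau,\tau')\cap Q$ that it sees is within digit distance $r/2$ of $u$. By Lemma~\ref{lem:typical}, at most a fraction $\delta$ of the $y$ are not typical. We claim that
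\begin{equation}\label{eq:onestep}
W_a(y)\sim W_{a+1}(y)\quad\text{if $y$ is typical for $(s_a,s_{a+1})$.}
\end{equation}

Start from $\eta^{s_a}\cap Q\cap U$ and add the disjoint sets $Z\cap U$, $Z\in\cZ$, beginning with those that lower the number of sites in $Q_1\setminus\Xi$. By \eqref{eq:E0}, the result agrees with $\eta^{s_{a+1}}\cap U$ on $Q_1\setminus\Xi$. So this number is at most $b$ at both ends, and hence throughout. The image under $\cR_y$ therefore never has more than $b+c_0$ sites in $\widehat Q$.

Since $y$ is typical, $\cR_y(Z\cap U)=\cR_yZ=\partial(\Fill(Z)^y)$. This is empty or one translate of $T$, because $\diam Z<\rho$. Finally, add $\cR_y(\partial E_0\cap U)=\partial(E_0^y)$ one translate of $T$ at a time. This changes only exceptional points, and it ends in a set that agrees with $W_{a+1}(y)$ on $\widehat Q$. This proves \eqref{eq:onestep}.

\medskip
\textbf{Step 3: The errors do not accumulate.}
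Let $\theta_a$ be the fraction of $y\in u+G_i$ with $W_a(y)\not\sim W_0(y)$. Then $\theta_0=0$, and $|\theta_{a+1}-\theta_a|\le\delta$ by \eqref{eq:onestep}. The number of steps may be far larger than $1/\delta$. To use the gap lemma, we show that $\theta_{a+1}$ is within $\delta$ of $\mathcal V_{12b}$.

The set $F=(\eta^s\cap Q\cap U)\cup O_a\cup O_{a+1}$ has at most $3b$ sites. Let $y$ and $y'$ be typical for $(s_a,s_{a+1})$, with $\cR_y\{p\}=\cR_{y'}\{p\}$ for all $p\in F$. Then $W_0(y)=W_0(y')$. We claim that $W_{a+1}(y)\sim W_{a+1}(y')$.

The difference of these two sets is $V=\cR_yI_{a+1}\oplus\cR_{y'}I_{a+1}$. If $x_{a+1}\notin\Xi_0$, then $V$ misses $\widehat Q$ and there is nothing to prove. Otherwise \eqref{eq:E0} gives
\[
\partial E_0\cap U=I_{a+1}\oplus I\oplus F',\qquad\text{with }I\in\{\emptyset,I_a\}\text{ and }F'\subset F.
\]
By typicality and \eqref{eq:commute}, this set has a neutral image under both $\cR_y$ and $\cR_{y'}$. Adding the two images, we find that $V\oplus(\cR_yI\oplus\cR_{y'}I)$ is neutral. Its two summands lie within distance $3$ of $\hat x_{a+1}$ and $\hat x_a$ respectively, and $|\hat x_{a+1}-\hat x_a|>\gamma_0+6$. By Lemma~\ref{lem:neutral}(iii), $V$ is neutral. Flipping its filling changes only exceptional points, which proves the claim.

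Thus, for typical $y$, whether $W_{a+1}(y)\sim W_0(y)$ depends only on the sets $\cR_y\{p\}$ with $p\in F$. Now $\cR_y\{p\}=\{x\}$ means that $y\in p-\rho x+G_i$, and at most four $x$ are possible for each $p$. So $\theta_{a+1}$ is indeed within $\delta$ of $\mathcal V_{12b}$.

Apply Lemma~\ref{lem:gap} with $\varepsilon=1/(2n)$. The gap it provides has length at least $\exp(-(\ln\beta)^C)>3\delta$, so the sequence $(\theta_a)$ cannot cross it. Hence, for every $u\in B(z,30bL)$ and every $a$,
\begin{equation}\label{eq:theta}
\theta_a\le\frac1{2n}.
\end{equation}

\medskip
\textbf{Step 4: The $L$-clusters are neutral.}
Let $Z$ be an $L$-cluster of $D=D(s,s_a)$ that meets $B(z,20bL)$. It lies in $B(z,30bL)$ by \eqref{eq:diam}, and $|Z|<n$ by Lemma~\ref{lem:typical}. Suppose that $Z$ is not neutral.

Each of the $3^i$ classes given by Lemma~\ref{lem:charge} sees a site of $Z$. So there is $u\in Z$ such that $\cR_yZ$ is not neutral for at least a fraction $1/n$ of the $y\in u+G_i$. Use Steps 2 and 3 with this $u$. By \eqref{eq:theta}, one of these $y$ is typical for $(s,s_a)$ and satisfies $W_a(y)\sim W_0(y)$. Fix this $y$ and drop it from $W_0$ and $W_a$.

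The sites of $D\cap Q$ seen by $y$ are at pairwise digit distance at most $r$. Those in $Z$ are therefore at distance more than $L$ from the others. Hence
\[
W_0\oplus W_a=\cR_yZ\oplus\cR_y\big((D\cap Q)\setminus Z\big),
\]
and the two sets on the right are at distance more than $\lambda2^{b'}-2$.

Let $S$ be the set of $x$ such that $x+T$ is used an odd number of times in a path realising $W_0\sim W_a$. Then $\partial S=W_0\oplus W_a$ on $\widehat Q$. Consider the balls of radius $2^{b'+2}+1$ around the at most $2b'$ points of $(W_0\cup W_a)\cap\widehat Q$. By Lemma~\ref{lem:barrier}, if $x\in S$ and $B(x,2^{b'+2})\subset\widehat Q$, then $x+T$ lies in one of these balls.

Group the balls into components under intersection. A component $K$ has diameter at most $2b'(2^{b'+3}+2)<\lambda2^{b'}-2$. Suppose that $K$ meets $\cR_yZ$. Since $\lambda/4\ge32b$, the component is far from the boundary of $\widehat Q$, and therefore
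\[
\cR_yZ\cap K=\partial S\cap K=\partial(S\cap K).
\]
These components cover $\cR_yZ$, so $\cR_yZ$ is neutral. This contradiction shows that $Z$ is neutral.

\medskip
\textbf{Step 5: The spin at $z$.}
Let $\Phi_a\in\F_2$ be the value at $z$ of $\sigma^s\oplus\sigma^{s_a}\oplus\bigoplus_Z\Fill(Z)$, where $Z$ runs over the clusters considered in Step 4. Clearly $\Phi_0=0$. We show that $\Phi_{a+1}=\Phi_a$.

Let $K$ be the union of the components of $\mathcal G_a$ that meet $B(z,10bL)$. By \eqref{eq:diam}, $K\subset B(z,20bL)$. The set $K\cap D(s,s_a)$ is a union of clusters from Step 4. By \eqref{eq:diam} and Lemma~\ref{lem:neutral}(ii), it includes all those whose filling contains $z$. The same holds with $a+1$ in place of $a$. By additivity, $\Phi_a+\Phi_{a+1}$ is the value at $z$ of
\[
\sigma^{s_a}\oplus\sigma^{s_{a+1}}\oplus\Fill\big(K\cap D(s_a,s_{a+1})\big).
\]
Each member of $\cZ$ and each piece of $\Xi$ is either contained in $K$ or disjoint from it. So by \eqref{eq:E0} the last filling equals
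\[
(E_0\cap K)\oplus\bigoplus_{Z\in\cZ,\,Z\subset K}\Fill(Z).
\]
At $z$ this agrees with $E\oplus\bigoplus_{Z\in\cZ}\Fill(Z)$, which is $\sigma^{s_a}\oplus\sigma^{s_{a+1}}$ by \eqref{eq:E}. Hence $\Phi_a=0$ for all $a$.

At the last index $s_a=s'$, and $D(s,s')\cap Q$ lies in a union of two thin sets. By \eqref{eq:thin}, the clusters of Step 4 then have at most $2b$ sites. Together with Step 4 and $\Phi_a=0$, this says that $(s,s')$ is $L$-regular at $z$.
\end{proof}

\subsection{Combining the windows}
\begin{proof}[Proof of Theorem \ref{thm:barrier}]
By Lemma~\ref{lem:good}, with probability at least $1-e^{-3\beta}$ the following three events all occur.
\begin{itemize}
\item The restricted process agrees with the original one in $B(0,t)$.
\item All the $\eta^s$ are good.
\item Both $\eta(0)$ and $\eta(t)$ are thin in $B(0,\lambda\ell_J)$.
\end{itemize}
Assume this, and suppose that the pair formed by the first and the last configuration is not $\ell_J$-regular at the origin. Then it gives an $\ell_J$-crossing.

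Apply Proposition~\ref{prop:descent} $J$ times. We obtain nested balls, nested time intervals and finally a $1$-crossing $(x,s,s')$. If $s'=s+1$, then $D(s,s')$ is a translate of $T$ whose filling is the flipped spin, and the pair is $1$-regular everywhere. So there is a time $\tau$ with $s<\tau<s'$. It lies strictly inside all the nested intervals. Hence $\eta^\tau$ contains a crowd in each of the $J$ disjoint differences of consecutive balls, which contradicts (G3).

The pair is therefore $\ell_J$-regular at the origin. If $\sigma_0(t)\ne\sigma_0(0)$, then the origin lies in the filling $S$ of a neutral $\ell_J$-cluster of $\eta(0)\oplus\eta(t)$ with at most $2b$ sites. This cluster has diameter at most $2b\ell_J\le2^{\alpha'\beta}$, and the theorem holds with $m=2b$.
\end{proof}

\end{document}
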